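\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\Ai{{\rm Ai}}
\def\Cov{{\rm Cov}}
\def\Dom{{\rm Dom}}
\def\mF{\mathfrak{F}}
\def\cH{{\cal H}}
\def\cR{{\cal R}}
\def\cD{{\cal D}}
\def\cC{{\cal C}}
\def\cG{{\cal G}}
\def\cO{{\cal O}}
\def\1{{\bf 1}}
\def\ve{\varepsilon}
\def\tof{\rightsquigarrow}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}

\title{Airy Operator on Fock Space and Relaxation\\
of Dyson's Model at the Soft Edge}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Near its rightmost particle, Dyson's model of Brownian particles with repulsive force proportional to $\beta/x$ converges to a stationary infinite particle system, the Airy$_\beta$ line ensemble. For $\beta=2$ this system is solved by determinants. We diagonalize it for every $\beta>0$. Its Markov semigroup is carried by a unitary map onto the semigroup of a free Bose field on the half line, which does not depend on $\beta$. The map is specified by an explicit self-adjoint operator, the Dirichlet Airy operator coupled to the Bose field, whose spectral measure at the boundary is the particle configuration. At $\beta=\infty$ the coupling disappears and the configuration is the zero set of the Airy function. It follows that, apart from the constants, the generator has purely absolutely continuous spectrum $[0,\infty)$, and that time correlations of smooth local observables have complete asymptotic expansions in $1/t$. For the rightmost particle, whose law is the Tracy--Widom distribution with mean $m_1$, the covariance is
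$(2/\beta)\{t^{-2}+2m_1t^{-4}+4(1-2/\beta)t^{-5}+\cdots\}$.
\end{abstract}

\section{Introduction}

\subsection{Dyson's model at the soft edge}

Brownian particles on a line which repel each other with the force $1/x$ are a basic test case for the dynamics of systems with long-range interaction. The force is not summable, so the infinite system has to be obtained as a limit. Even when the limit is known to exist, there is no general method which tells us how it loses its memory.

Fix $\beta>0$. We consider Dyson's model \cite{Dys} in a harmonic trap,
\begin{equation}
dx_i=\sqrt2\,dB_i+\Big(\sum_{j\ne i}\frac{\beta}{x_i-x_j}-x_i\Big)dt,
\qquad 1\le i\le N,
\label{eq:sde}
\end{equation}
which is well posed for all $\beta>0$ \cite{CL}. It is reversible with respect to
\[
\mu_N(dx)\ \propto\ \prod_{i<j}|x_i-x_j|^\beta\, e^{-\sum_i x_i^2/2}\,dx .
\]
Throughout the paper
\[
\theta=\beta/2,\qquad M=\theta N,\qquad \ve=N^{-1/3}.
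\]
The {\it edge coordinates} $\xi_1\ge\xi_2\ge\cdots\ge\xi_N$ are the numbers $\ve^{-2}(x_i/\sqrt M-2)$ arranged in decreasing order. In equilibrium, for every $k$,
\begin{equation}
(\xi_i(\ve t))_{1\le i\le k}\ \longrightarrow\ (A_i(t))_{1\le i\le k}
\quad\mbox{as } N\to\infty
\label{eq:ale}
\end{equation}
in law, uniformly on compact time intervals. The limit $A(t)=(A_i(t))_{i\ge1}$ is the {\it Airy$_\beta$ line ensemble}. For $\beta=2$ see \cite{PS,CH}; the convergence is due to Landon \cite{Lan} for $\beta\ge1$ and to Gorin, Xu and Zhang \cite{GXZ} for all $\beta>0$, with another proof by Huang and Zhang \cite{HZ}. The law $\mu$ of $A(0)$ is the Airy$_\beta$ point process \cite{RRV}. Our $A(t)$ is the process of \cite{KT,HZ} at time $2t$.

For $\beta=2$, Katori and Tanemura \cite{KT} placed one particle on each zero $a_1>a_2>\cdots$ of the Airy function. They computed all space-time correlations of the resulting infinite system and showed that it relaxes to $A(t)$. The approach to equilibrium is also understood quantitatively in this case. The two-time distribution of $A_1$ has an expansion in $t^{-2}$, obtained by Adler and van Moerbeke \cite{AvM} and Widom \cite{Wid}, and carried further by Shinault and Tracy \cite{ST}. All of this rests on determinants, as does the recent extension to general initial data in the $\beta=2$ part of \cite{AL}.

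For general $\beta$ much has been learned about existence and universality. There are infinite-dimensional stochastic differential equations \cite{OT,Lan,Osa}, formulas for joint moments as sums of integrals over Brownian paths \cite{GXZ}, a characterization through the Stieltjes transform with applications to convergence \cite{HZ,HXX}, and a Gaussian free field limit \cite{GZ}. Two questions have, to our knowledge, remained open. What takes the place of the determinantal solution, and in particular what is the spectral decomposition of the infinite system? How fast does it relax? Outside $\beta=2$ and the Gaussian limit $\beta=\infty$ \cite{GK}, we know only of numerical evidence on the decay of the covariance, for $\beta=1$ \cite{BFP}. In the present paper we answer both questions for every $\beta>0$.

\subsection{Zeros of the Airy function and a Bose field}

The relaxation in \cite{KT} is proved by expanding in the orthonormal basis $\Ai(\omega+a_j)/\Ai'(a_j)$ of $L^2(0,\infty)$. These are the eigenfunctions of $d^2/d\omega^2-\omega$ with the Dirichlet condition, and each has derivative $1$ at the origin. Hence the spectral measure of this operator at the boundary is exactly $\sum_j\delta_{a_j}$, with all weights equal to one.

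We show that this picture persists at finite $\beta$ once the operator is coupled to a Bose field $b(\sigma),b^*(\sigma)$, $\sigma>0$. With $S_\sigma$ the translation of $\omega$ by $\sigma$, put
\begin{equation}
L=\frac{d^2}{d\omega^2}+\Big(\frac2\beta-1\Big)\omega
+\sqrt{\frac2\beta}\int_0^\infty\!\sqrt\sigma\,
\big\{b(\sigma)S_\sigma+b^*(\sigma)S_\sigma^*\big\}\,d\sigma .
\label{eq:Lformal}
\end{equation}
The spectral measure of $L$ at the boundary is now a measure whose values are operators on the Fock space. Our main result, Theorem \ref{thm:main}, says that these operators are the multiplications by the Airy$_\beta$ point process, that the Fock space is the whole of $L^2(\mu)$, and that the time evolution is generated by the {\it free} Hamiltonian $\int_0^\infty\sigma\,b^*(\sigma)b(\sigma)d\sigma$. Thus the interaction can be removed from the dynamics completely, and $\beta$ survives only in the formula for the particle positions. The long-time expansion, Theorem \ref{thm:exp}, is then obtained by solving a differential equation near $\omega=0$.

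The algebra that we use is known. The eigenfunctions of (\ref{eq:sde}) are generalized Hermite polynomials, which are built from Dunkl operators \cite{Dun,BF,Ros}. The description of a Dunkl operator in terms of power sums is due to Nazarov and Sklyanin \cite{NS}, see also \cite{SV}, and the last two terms of (\ref{eq:Lformal}) are a continuum version of their Lax operator. Regarding power sums as bosons is the collective field method of physics \cite{AMOS}, and at $\beta=2$ it is the boson-fermion correspondence. Operator expansions into weighted walks were used to compute moments at the edge in \cite{GXZ,Xu}. What is new here is the passage to the limit at the level of Hilbert spaces. The edge sees power sums of degree of order $N^{1/3}$, and these are far from being local observables. We have to show that the states which they generate are, in the limit, exactly the functions of the particles near the edge.

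Section 2 contains the definitions and the main results. In Sect.~3 we collect the properties of the finite system that are needed. The proofs of the results are given in Sect.~4.

\section{Preliminaries and Main Results}

Inner products are linear in the second argument. Constants $C,c$ may depend on $\beta$ but not on $N$.

\subsection{Fock space}

Let $\mF=\bigoplus_{n\ge0}L^2_{\rm sym}((0,\infty)^n)$, with vacuum $\Omega=(1,0,0,\dots)$. We write
\[
(b(\omega)\psi)_n(\omega_1,\dots,\omega_n)
=\sqrt{n+1}\,\psi_{n+1}(\omega,\omega_1,\dots,\omega_n),
\]
and $b^*(f)$ for the operator which creates a boson in the state $f\in L^2(0,\infty)$. The free Hamiltonian $H$ multiplies $\psi_n$ by $\omega_1+\cdots+\omega_n$.

We also need the space $\mF^\bullet=\mF\otimes L^2(0,\infty)$ of $\mF$-valued functions $u(\omega)$. A prime denotes the derivative in $\omega$, and $K=H+\omega$ is the total energy. A vector has {\it finite energy} if it is in the range of $\1(H\le R)$, respectively $\1(K\le R)$, for some $R$. Define $\nabla:\Dom(H^{1/2})\to\mF^\bullet$ by
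\begin{equation}
(\nabla\psi)(\omega)=\sqrt{\theta\omega}\;b(\omega)\psi .
\label{eq:nabla}
\end{equation}
Then $\nabla^*\nabla=\theta H$, and $\nabla f(H)=f(K)\nabla$ for bounded $f$.

\subsection{The Airy operator on Fock space}

On $\mF^\bullet$ put
\[
(Bu)(\omega)=\int_0^\omega\sqrt\sigma\,b(\sigma)u(\omega-\sigma)\,d\sigma,
\qquad
W=(\theta^{-1}-1)\,\omega+\theta^{-1/2}(B+B^*).
\]
The operator $B$ conserves $K$. If $u=\1(K\le R)u$, the Schwarz inequality gives $\|Bu\|^2\le R\la u,Hu\ra\le R^2\|u\|^2$. Hence $W$ commutes with $K$ and
\begin{equation}
\|Wu\|\le C\|Ku\| .
\label{eq:Wbound}
\end{equation}
Let $\cD$ be the set of $u$ of finite energy in the Sobolev space ${\rm H}^2((0,\infty);\mF)$ with $u(0)=0$. The precise form of (\ref{eq:Lformal}) is
\[
Lu=u''+Wu,\qquad u\in\cD .
\]

\begin{prop}\label{prop:sa}
The operator $L$ is essentially self-adjoint on $\cD$, and the elements of $\cD$ with finitely many bosons form a core. If $u$ is in the domain of the closure, then for every $R$ the function $\1(H\le R)u$ is locally in ${\rm H}^2$ on $[0,\infty)$ and vanishes at $0$, and $u''=Lu-Wu$.
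\end{prop}

The closure is again denoted by $L$. Let $\cG$ be the set of continuous $g:\R\to\C$ such that $(1+|x|)g(x)$ is bounded. For $g\in\cG$ and $\psi\in\Dom(H)$ set
\begin{equation}
T_g\psi=g(L)\big\{\psi\otimes\varphi''+W(\psi\otimes\varphi)\big\}
-Lg(L)(\psi\otimes\varphi),
\label{eq:T}
\end{equation}
where $\varphi$ is a Schwartz function on $[0,\infty)$ with $\varphi(0)=1$. The right side vanishes for a function with $\varphi(0)=0$, so $T_g$ does not depend on the choice of $\varphi$. By (\ref{eq:Wbound}), $T_g$ is bounded from $\Dom(H)$ to $\mF^\bullet$. Formally $T_g\psi=-g(L)(\psi\otimes\delta_0')$, so that $T_h^*T_g$ is the integral of $\bar hg$ against the spectral measure of $L$ at the boundary.

For $z\notin\R$ let $r_z(x)=(z-x)^{-1}$, and let $\kappa=\sqrt z$ have positive real part. The choice $\varphi=e^{-\kappa\omega}$ gives
\begin{equation}
T_{r_z}\psi=\psi\otimes e^{-\kappa\omega}+(z-L)^{-1}W(\psi\otimes e^{-\kappa\omega}).
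\label{eq:weyl}
\end{equation}

\subsection{Statement of results}

For a configuration $\xi=(\xi_1\ge\xi_2\ge\cdots)$ we write $\ell_g(\xi)=\sum_ig(\xi_i)$.

\begin{thm}\label{thm:main}
Let $\beta>0$. The process $A(t)$ is Markovian and reversible. Let $P_t$ be its semigroup on $L^2(\mu)$. There is a unique unitary operator $U$ from $L^2(\mu)$ onto $\mF$ such that $U1=\Omega$ and the following hold.

\noindent{\rm (i)} $UP_tU^{-1}=e^{-tH}$ for $t\ge0$.

\noindent{\rm (ii)} If $g,h\in\cG$ and $UF,UG\in\Dom(H)$, then
\[
\int\bar F\,G\,\ell_{\bar hg}\,d\mu=\la T_hUF,\,T_gUG\ra .
\]
\end{thm}

\begin{cor}\label{cor}
{\rm (i)} On the orthogonal complement of the constants, the generator of $P_t$ (with the sign reversed) has Lebesgue spectrum $[0,\infty)$ of infinite multiplicity. The semigroups for different $\beta$ are unitarily equivalent.

\noindent{\rm (ii)} Let $t_1<\cdots<t_n$, let $g_j,h_j\in\cG$, and let $X_j=T_{h_j}^*T_{g_j}$, regarded as a form on $\Dom(H)$. Then
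\[
\E\prod_{j=1}^n\ell_{\bar h_jg_j}(A(t_j))
=\big\la\Omega,\,X_1e^{-(t_2-t_1)H}X_2\cdots e^{-(t_n-t_{n-1})H}X_n\Omega\big\ra .
\]
\end{cor}

The corollary is immediate from the theorem, since the operators $e^{-sH}X_je^{-s'H}$ are bounded for $s,s'>0$.

Let $\cO$ be the class of real smooth functions of finitely many coordinates $\xi_1,\dots,\xi_k$, all of whose derivatives grow at most polynomially. For $F\in\cO$ put
\[
\delta_nF=\sum_i\xi_i^n\frac{\partial F}{\partial\xi_i},\qquad
F_1=\mu(\delta_0F),\quad F_2=\mu(\delta_0^2F),\quad F_*=\mu(\delta_1F).
\]

\begin{thm}\label{thm:exp}
Let $\beta>0$ and $F,G\in\cO$. As $t\to\infty$, the covariance of $F(A(0))$ and $G(A(t))$ has an asymptotic expansion to all orders in integer powers of $1/t$. The coefficients are computed recursively from the one-time expectations $\mu(\delta_{n_1}\cdots\delta_{n_r}F)$ and $\mu(\delta_{n_1}\cdots\delta_{n_r}G)$. The expansion begins with
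\begin{equation}
\frac2\beta\bigg\{\frac{F_1G_1}{t^2}
+\frac{\beta^{-1}F_2G_2+F_1G_*+F_*G_1}{t^4}
+4\Big(1-\frac2\beta\Big)\frac{F_1G_1}{t^5}\bigg\}+O(t^{-6}).
\label{eq:cov}
\end{equation}
In particular, with $m_i=\E A_i(0)$,
\begin{equation}
\Cov(A_i(0),A_j(t))=\frac2\beta\Big\{\frac1{t^2}+\frac{m_i+m_j}{t^4}
+\frac{4(1-2/\beta)}{t^5}\Big\}+O(t^{-6}),
\label{eq:covA}
\end{equation}
and the rate of relaxation is given by
\begin{equation}
\|P_tF-\mu(F)\|_{L^2(\mu)}=\frac{|F_1|}{\sqrt{2\beta}\;t}+O(t^{-2}).
\label{eq:rate}
\end{equation}
\end{thm}

\subsection{Remarks on the results}

(1) For $\beta=2$ and $i=j=1$, (\ref{eq:covA}) reads $t^{-2}+2m_1t^{-4}+O(t^{-6})$, in agreement with \cite{AvM,Wid,ST}. An odd power of $1/t$ appears for every other value of $\beta$.

\smallskip\noindent
(2) If we formally put $\beta=\infty$, then $L=d^2/d\omega^2-\omega$, and (\ref{eq:weyl}) is $\psi\otimes\Ai(\omega+z)/\Ai(z)$. Theorem \ref{thm:main} (ii) becomes the statement that the configuration is $\sum_j\delta_{a_j}$.

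\smallskip\noindent
(3) Our results are statements in $L^2(\mu)$. Formula (\ref{eq:rate}) measures relaxation in mean square over initial configurations drawn from $\mu$. It does not give the rate for one prescribed configuration such as the zero set of $\Ai$. We also make no claim that the series in Theorem \ref{thm:exp} converges.

\section{Properties of the Finite Particle System}

\subsection{Dunkl operators and power sums}

Let $\cH_N$ be the space of symmetric functions in $L^2(\mu_N)$. Let $\cH_N^\bullet$ be the space of functions in $L^2(\mu_N)$ which are symmetric in $x_2,\dots,x_N$, with the inner product $N\int\bar uv\,d\mu_N$. We think of $x_1$ as a marked particle. Let $L_N$ be the multiplication by its edge coordinate $\ve^{-2}(x_1/\sqrt M-2)$, and let $\nabla_N=\ve^2\sqrt M\,\partial/\partial x_1$ be the derivative in this coordinate. For $F,G\in\cH_N$,
\begin{equation}
\la h(L_N)F,g(L_N)G\ra=\int\bar FG\,\ell_{\bar hg}\,d\mu_N,
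\qquad
\|\nabla_NF\|^2=\int\sum_i\Big|\frac{\partial F}{\partial\xi_i}\Big|^2d\mu_N .
\label{eq:marked}
\end{equation}
We denote by $P_t^N=e^{-tH_N}$ the semigroup of (\ref{eq:sde}) at time $\ve t$, acting on $\cH_N$.

Let $s_{ij}$ exchange $x_i$ and $x_j$. The Dunkl operators are
\[
D_i=\frac{\partial}{\partial x_i}+\theta\sum_{j\ne i}\frac{1-s_{ij}}{x_i-x_j}.
\]
We recall the following facts \cite{Dun,BF,Ros}. The $D_i$ commute, and on polynomials their adjoints in $L^2(\mu_N)$ are $D_i^*=x_i-D_i$. The map $f\mapsto f(D^*)1$ is a bijection of polynomials which commutes with permutations and satisfies
\begin{equation}
D_i\,f(D^*)1=(D_if)(D^*)1 .
\label{eq:inter}
\end{equation}
The images of the homogeneous polynomials of degree $d=0,1,\dots$ are mutually orthogonal and span $L^2(\mu_N)$. We call them the functions {\it of degree $d$}. On symmetric functions $H_N=\ve\sum_iD_i^*D_i$, and $H_N=\ve d$ in degree $d$.

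If $F$ is symmetric and locally Lipschitz, and $F$ and its gradient grow polynomially, then $\int(\partial_1F)v\,d\mu_N=\int F\,D_1^*v\,d\mu_N$ for all polynomials $v$. Hence $\nabla_N$ maps the component of $F$ of degree $d$ to the component of $\nabla_NF$ of degree $d-1$, and
\begin{equation}
\|\nabla_NF\|^2=\theta\,\|H_N^{1/2}F\|^2 .
\label{eq:dirichlet}
\end{equation}

Let $\Lambda=\C[p_1,p_2,\dots]$ with $\deg p_m=m$, and write $\partial_m$ for $\partial/\partial p_m$. We give $\Lambda$ the inner product for which $\|1\|=1$ and $(m\partial_m)^*=\theta p_m$. We extend it to $\Lambda[y]$, $\deg y=1$, by making the powers of $y$ orthonormal. Let $S$ be the multiplication by $y$, and put
\[
B_0=\sum_{m\ge1}S^m\,m\partial_m,\qquad
W_0=(1-\theta)\,y\frac{\partial}{\partial y}+B_0+B_0^* .
\]
For homogeneous $u\in\Lambda[y]$ of degree $d$, let $\tilde u$ be the polynomial obtained by substituting $y=x_1$ and $p_m=\sum_ix_i^m$, and define
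\[
ju=M^{-d/2}\,\tilde u(D^*)1 .
\]
The linear map $j$ sends the degree $d$ parts of $\Lambda$ and $\Lambda[y]$ onto those of $\cH_N$ and $\cH_N^\bullet$.

\begin{lem}\label{lem:lax}
The operator $W_0$ preserves the degree, has norm at most $Cd$ in degree $d$, and
\begin{equation}
D_1^*j=\sqrt M\,jS,\qquad D_1j=\sqrt M\,jS^*(1+W_0/M).
\label{eq:lax}
\end{equation}
\end{lem}

\begin{proof}
For $\gamma\in\Lambda$ of degree $d$ we have
\begin{equation}
\|S^*B_0\gamma\|^2=\sum_m\|m\partial_m\gamma\|^2=\theta d\,\|\gamma\|^2 .
\label{eq:euler}
\end{equation}
If $u=\sum_ky^ku_k$ has degree $d$, the coefficient of $y^n$ in $B_0u$ is the sum $\sum_{m=1}^nm\partial_mu_{n-m}$ of at most $d$ terms. So $\|B_0u\|^2\le\theta d^2\|u\|^2$ by the Schwarz inequality and (\ref{eq:euler}).

The first identity in (\ref{eq:lax}) is clear. For $k\ge1$,
\[
D_1x_1^k=\{M+(1-\theta)k\}x_1^{k-1}+\theta\sum_{m=1}^{k-1}x_1^{k-1-m}\tilde p_m ,
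\]
while $D_1(x_1^k\tilde\gamma)=(D_1x_1^k)\tilde\gamma+x_1^k\,\partial\tilde\gamma/\partial x_1$ for $\gamma\in\Lambda$ and $k\ge0$. Thus $D_1\tilde u$ is the polynomial associated with $S^*(M+W_0)u$. Now use (\ref{eq:inter}).
\end{proof}

\begin{lem}\label{lem:gram}
For $u,v\in\Lambda[y]$ of degree $d$,
\[
\big|\la ju,jv\ra_{L^2(\mu_N)}-\la u,v\ra\big|\le(e^{Cd^2/N}-1)\,\|u\|\,\|v\| .
\]
\end{lem}

\begin{proof}
Write $\la ju,jv\ra_{L^2(\mu_N)}=\la u,\Gamma_dv\ra$ and $\eta_d=\|\Gamma_d-1\|$, so that $\eta_0=0$. For $d\ge1$ we decompose $\Gamma_d$ into blocks according to $\Lambda[y]=\Lambda\oplus S\Lambda[y]$.

By (\ref{eq:lax}), $S^*\Gamma_d=\Gamma_{d-1}S^*(1+W_0/M)$. Therefore the off-diagonal blocks have norm at most $C(1+\eta_{d-1})d/N$, and the block on $S\Lambda[y]$ is within $\eta_{d-1}+C(1+\eta_{d-1})d/N$ of the identity. For $\gamma,\gamma'\in\Lambda$ of degree $d$,
\[
d\,\la j\gamma,j\gamma'\ra_{L^2(\mu_N)}
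=N\la D_1j\gamma,D_1j\gamma'\ra_{L^2(\mu_N)}
=\theta^{-1}\la S^*B_0\gamma,\Gamma_{d-1}S^*B_0\gamma'\ra .
\]
By (\ref{eq:euler}) the block on $\Lambda$ is within $\eta_{d-1}$ of the identity. Altogether $1+\eta_d\le(1+\eta_{d-1})(1+Cd/N)$.
\end{proof}

\subsection{Contraction and rigidity}

Let $\cC$ be the class of bounded Lipschitz functions of finitely many coordinates $\xi_1,\dots,\xi_k$. It is dense in $L^2(\mu)$. Lipschitz constants always refer to the maximum norm of the edge coordinates.

\begin{lem}\label{lem:contr}
For $\Phi\in\cC$, the Lipschitz constant of $P_t^N\Phi$ is at most that of $\Phi$.
\end{lem}

\begin{proof}
Drive two ordered solutions $x,x'$ of (\ref{eq:sde}) by the same Brownian motions. The drifts are integrable and there is no boundary term \cite{CL}, so $u=x-x'$ is absolutely continuous. For even $p$,
\[
\frac1p\frac d{dt}\sum_iu_i^p=-\sum_iu_i^p
-\beta\sum_{i<j}\frac{(u_i^{p-1}-u_j^{p-1})(u_i-u_j)}{(x_i-x_j)(x_i'-x_j')}\le0 .
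\]
Let $p\to\infty$.
\end{proof}

Put $\lambda_i=x_i/\sqrt M$ and $s(z)=N^{-1}\sum_i(\lambda_i-z)^{-1}$. Let $\rho$ be the semicircle density on $[-2,2]$ and $m(z)$ its Stieltjes transform. We use the following consequence of the optimal local law of Bourgade, Mody and Pain \cite[Theorem 1.1]{BMP}: there is $\eta_0>0$ such that
\begin{equation}
\E\,|s(E+i\eta)-m(E+i\eta)|\le\frac{C}{N\eta},\qquad |E|\le2,\quad0<\eta\le\eta_0 .
\label{eq:bmp}
\end{equation}
Define $\bar\xi_i$ by $N\int_{2+\ve^2\bar\xi_i}^2\rho=i-1/2$. Note that $\bar\xi_i\le-c\,i^{2/3}$.

\begin{lem}\label{lem:rigid}
With $\hat\imath=\min(i,N+1-i)$, for all large $N$, all $i$ and all $r>0$,
\[
\mu_N\big(|\xi_i-\bar\xi_i|>r\,\hat\imath^{-1/3}\log(1+\hat\imath)\big)\le Ce^{-cr}.
\]
\end{lem}

\begin{proof}
Let $E=2-\tau\in[-1,2-\ve^2]$ and $n=N\tau^{3/2}\ge1$. The number of $\lambda_i$ in $[E,2]$, minus $N\int_E^2\rho$, equals $(N/\pi)\,{\rm Im}\int(s-m)\,dz$. Here the path goes up from $E$ to height $\min(\tau,\eta_0)$, then horizontally, and then down to $2$. We cut the two vertical sides at the heights $\eta=\tau/n$ and $\eta=\ve^2$ respectively. By (\ref{eq:bmp}) the part above the cuts contributes at most $C\log(2+n)$ in mean. For the parts below the cuts we use
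\[
\Big|\int_0^\eta{\rm Re}\,s(x+iv)\,dv-\eta\,{\rm Re}\,s(x+i\eta)\Big|\le C\eta\,{\rm Im}\,s(x+i\eta),
\]
which holds for the Stieltjes transform of any positive measure, as one checks for a point mass. Since $N\eta\,{\rm Im}\,m\le C$ at both cuts, these parts contribute at most $C$ in mean.

The variable $\xi_1$ is tight. For fixed $R$, the number of $\lambda_i$ in $[2,2+R\ve^2]$ is at most $2N\eta\,{\rm Im}\,s(2+i\eta)$ with $\eta=R\ve^2$, which has bounded mean. Hence, with probability at least $7/8$, the number of $\lambda_i>E$ is within $C\log(2+n)$ of $N\int_E^2\rho$. Applying this at two values of $E$ gives
\[
\mu_N\big(|\xi_i-\bar\xi_i|\le C\,i^{-1/3}\log(1+i)\big)\ge3/4
\]
for $i_0\le i\le(N+1)/2$. The same holds for $i<i_0$ by tightness, and for the other half of the indices, with $\hat\imath$ in place of $i$, by the symmetry $x\mapsto-x$. The law of the ordered configuration is log-concave. Borell's lemma \cite{Bor} therefore turns this bound into the exponential tail.
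\end{proof}

We record the consequences which will be used. They hold uniformly in large $N$.
\begin{itemize}
\item[(R1)] $\max_{k<i\le N-k}|\xi_i-\bar\xi_i|\to0$ in probability as $k\to\infty$.
\item[(R2)] For every $p<\infty$, the $L^p$ norm of $(1+|\xi_i|)^{-2}$ is at most $C_p\,i^{-4/3}$, and that of $\xi_i$ is bounded for fixed $i$.
\item[(R3)] For fixed $R$ the number of $\xi_i>-R$ exceeds $n\ge2$ with probability at most $Ce^{-cn/\log n}$. So its $L^p$ norm is at most $Cp\log p$ for $p\ge2$.
\end{itemize}
The bounds (R2) and (R3) pass to $\mu$. By (R3), $\ell_g$ satisfies Carleman's condition under $\mu$ for real $g\in{\rm C}_c^\infty(\R)$. If each coordinate of a measure on $\R^n$ satisfies this condition, polynomials are dense in its $L^2$ space \cite[Theorem 2.3]{dJ}. Hence {\it the polynomials in the variables $\ell_g$, with $g\in{\rm C}_c^\infty(\R)$ real, are dense in $L^2(\mu)$.}

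\section{Proof of Results}

\subsection{Proof of Proposition \ref{prop:sa}}

The operator is symmetric on $\cD$. Let $v\in\Dom(L^*)$. By (\ref{eq:Wbound}), $Wv$ is defined and square integrable on each set $\{K\le R\}$. We test $v$ against $\psi\otimes f$, where $\psi$ has finite energy, $f\in{\rm C}_c^\infty[0,\infty)$ and $f(0)=0$. This shows that $\1(H\le R)v$ is locally in ${\rm H}^2$, vanishes at $0$, and that $v''=L^*v-Wv$.

Suppose $L^*v=\pm iv$ and $\|v\|=1$. Let $\chi$ be a smooth cutoff which is $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Put $\chi_R=\chi((H+\omega)/R)$ and $w=\chi_Rv\in\cD$. Since $\chi_R$ commutes with $W$, we have $Lw=\pm iw+2\chi_R'v'+\chi_R''v$. Using $\chi_Rv'=w'-\chi_R'v$, we obtain
\[
-\|w'\|^2+\la w,Ww\ra=\la w,Lw\ra=\pm i\|w\|^2+O\big(R^{-1}(1+\|w'\|)\big).
\]
The real part and (\ref{eq:Wbound}) give $\|w'\|\le CR^{1/2}$. The imaginary part then gives $\|w\|^2\le CR^{-1/2}$, which contradicts $\|w\|\to1$ as $R\to\infty$. So $L$ is essentially self-adjoint.

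Finally, truncating the number of bosons commutes with $d^2/d\omega^2$ and with $K$. By (\ref{eq:Wbound}) the truncations of $u\in\cD$ converge to $u$ in the graph norm. \qed

\subsection{Convergence of operators}

Let $e_k=\ve^{-1/2}\1_{((k-1)\ve,k\ve]}$. We embed $\Lambda$ isometrically in $\mF$, and $\Lambda[y]$ in $\mF^\bullet$, by the identifications
\[
1=\Omega,\qquad\sqrt{\theta/k}\;p_k=b^*(e_k),\qquad y^{k-1}=e_k .
\]
Then $S$ is the translation by $\ve$. We write $H_N$ also for $\ve$ times the degree on $\Lambda$, and put $W_N=\ve W_0/\theta$. In this notation
\[
\frac\ve\theta B_0=\theta^{-1/2}\sum_m\sqrt{m\ve}\;S^m\!\int_{(m-1)\ve}^{m\ve}b(\sigma)\,d\sigma,
\qquad
(\ve^{1/2}S^*B_0\gamma)(\omega)=\sqrt{\theta\ve\lceil\omega/\ve\rceil}\;b(\omega)\gamma .
\]
Suppose that $\gamma_N\in\Lambda$ and $u_N\in\Lambda[y]$ have degree $O(1/\ve)$ and converge to $\psi\in\mF$ and $u\in\mF^\bullet$. Then
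\begin{equation}
H_N\gamma_N\to H\psi,\qquad\ve^{1/2}S^*B_0\gamma_N\to\nabla\psi,\qquad W_Nu_N\to Wu .
\label{eq:riemann}
\end{equation}
Indeed, by Lemma \ref{lem:lax} and (\ref{eq:euler}) these operators are uniformly bounded in degree $O(1/\ve)$. So it suffices to consider the projections of continuous compactly supported kernels with finitely many bosons, and for these (\ref{eq:riemann}) is the convergence of Riemann sums.

Put $d_N=\lfloor N^{2/5}\rfloor$, so that $d_N^2/N\to0$ and $\ve d_N\sim N^{1/15}$. Let $\Pi_N$ be the orthogonal projection of $\mF$, or of $\mF^\bullet$, onto the polynomials of degree at most $d_N$. It converges strongly to the identity. Define
\[
J=j\Pi_N:\mF\to\cH_N,\qquad J=N^{-1/2}j\Pi_N:\mF^\bullet\to\cH_N^\bullet .
\]
By Lemma \ref{lem:gram}, $\|J^*J-\Pi_N\|\to0$. Since $x_1=D_1+D_1^*$, Lemma \ref{lem:lax} gives, in degrees less than $d_N$, the exact formulas
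\begin{equation}
L_NJu=J\big\{\ve^{-2}(S+S^*-2)u+S^*W_Nu\big\},\qquad
\nabla_NJ\gamma=J(\ve^{1/2}S^*B_0\gamma).
\label{eq:exact}
\end{equation}

For $v_N$ in $\cH_N$ or $\cH_N^\bullet$ we write $v_N\tof v$, and call $v$ the {\it Fock limit}, if $\|v_N-Jv\|\to0$. Inner products then converge. A sequence which can be approximated arbitrarily well, as $N\to\infty$, by sequences with Fock limits has a Fock limit. A bounded sequence converges {\it weakly} to $v$ if $\la Jw,v_N\ra\to\la w,v\ra$ for all $w$. For uniformly bounded operators, $Z_N\tof Z$ means that $v_N\tof v$ implies $Z_Nv_N\tof Zv$.

\begin{lem}\label{lem:op}
{\rm (i)} $P_t^N\tof e^{-tH}$.

\noindent{\rm (ii)} $g(L_N)\tof g(L)$ for bounded continuous $g$. If $v_N\to v$ weakly and $L_Nv_N$ is bounded, then $v\in\Dom(L)$ and $L_Nv_N\to Lv$ weakly.

\noindent{\rm (iii)} For $g\in\cG$ and $s>0$, the operators $Z_N=g(L_N)P_s^N:\cH_N\to\cH_N^\bullet$ are uniformly bounded, $Z_N\tof T_ge^{-sH}$, and $Z_N^*\tof(T_ge^{-sH})^*$.
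\end{lem}

\begin{proof}
(i) This follows from $P_t^NJ=Je^{-tH_N}\Pi_N$.

(ii) Let $u\in\cD$ have finitely many bosons, and put $u_N=\ve^{1/2}\sum_{k\ge1}y^{k-1}\Pi_Nu(k\ve)$. This polynomial has degree $O(1/\ve)$ and converges to $u$. Because $u(0)=0$, the vector $\ve^{-2}(S+S^*-2)u_N$ consists of the second difference quotients of $\Pi_Nu$, and it converges to $u''$. By (\ref{eq:riemann}) and (\ref{eq:exact}), $Ju_N\tof u$ and $L_NJu_N\tof Lu$. Such $u$ form a core, so the vectors $(z-L)u$ are dense for $z\notin\R$. Hence $r_z(L_N)\tof r_z(L)$, and the first assertion follows in the usual way. The second follows by testing against $Ju_N$.

(iii) Take $\varphi\in{\rm C}_c^\infty[0,\infty)$ with $\varphi(0)=1$, and put $\varphi_N=\ve^{1/2}\sum_{k\ge1}\varphi(k\ve)y^{k-1}$. Now there is a boundary term:
\[
\ve^{-2}(S+S^*-2)\varphi_N=\varphi_N''-\ve^{-3/2}y^0 ,
\]
where $\varphi_N''$ consists of the second difference quotients of $\varphi$. Let $\gamma\in\Lambda$ have degree at most $d_N/2$. Since $N^{-1/2}\ve^{-3/2}=1$, the vector $J(\ve^{-3/2}\gamma y^0)\in\cH_N^\bullet$ is the same function as $J\gamma\in\cH_N$. So (\ref{eq:exact}) gives
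\begin{equation}
g(L_N)J\gamma=g(L_N)J\big\{\gamma\varphi_N''+S^*W_N(\gamma\varphi_N)\big\}-L_Ng(L_N)J(\gamma\varphi_N),
\label{eq:TN}
\end{equation}
which is the discrete form of (\ref{eq:T}). Replace $\gamma$ by $e^{-sH_N}\gamma$. The maps which send $\gamma$ to the two arguments of $J$ on the right are then uniformly bounded, by Lemma \ref{lem:lax}. By (\ref{eq:riemann}) and the symmetry of $W_N$, these maps and their adjoints converge on vectors of finite energy with finitely many bosons, and hence strongly. The functions $g(x)$ and $xg(x)$ are bounded and continuous, so (ii) applies to the remaining factors. Finally, in degrees above $d_N/2$ the norm of $Z_N$ is at most $N^{1/2}\|g\|_\infty e^{-s\ve d_N/2}$, which tends to zero.
\end{proof}

\subsection{Construction of $U$}

We say that $F_N\in\cH_N$ converges {\it locally} to $F\in L^2(\mu)$ if for every $\delta>0$ there is $\Phi\in\cC$ with
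\[
\|F-\Phi\|_{L^2(\mu)}<\delta,\qquad\limsup_{N\to\infty}\|F_N-\Phi\|_{L^2(\mu_N)}<\delta .
\]
By (\ref{eq:ale}) inner products then converge. By (R2), each function in $\cO$, and each polynomial in the variables $\ell_{\bar hg}$ with $g,h\in\cG$, converges locally to the function given by the same expression. Local convergence is preserved under multiplication by a uniformly bounded, locally convergent sequence.

\begin{lem}\label{lem:mult}
Suppose that $G_N\in\cH_N$ has a Fock limit and is uniformly bounded and uniformly Lipschitz. If $F_N$ converges locally, then $F_NG_N$ has a Fock limit.
\end{lem}

\begin{proof}
By the density statement at the end of Sect.~3 we may assume that $F_N$ is a monomial in the $\ell_g$, with $g\in{\rm C}_c^\infty(\R)$ real. We use induction on its degree. Let $V_N$ be the product of $G_N$ and such a monomial, and suppose that $V_N\tof V$. By (R3), $V_N$ is bounded in $L^6(\mu_N)$.

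Take a real $h\in{\rm C}_c^\infty(\R)$ which is $1$ on the support of $g$. By (\ref{eq:marked}), (R3) and interpolation between $L^2$ and $L^6$,
\[
\|h(L_N)(V_N-P_s^NV_N)\|^2\le\|\ell_{h^2}\|_{L^2}\,\|V_N-P_s^NV_N\|_{L^4}^2
\le C\|V_N-P_s^NV_N\|_{L^2}^{1/2}.
\]
The last norm converges to $\|V-e^{-sH}V\|$, which is small for small $s$. Since $h(L_N)P_s^NV_N$ has a Fock limit by Lemma \ref{lem:op} (iii), so does $h(L_N)V_N$. By (\ref{eq:marked}),
\[
P_s^N(\ell_gV_N)=\big(g(L_N)P_s^N\big)^*h(L_N)V_N ,
\]
and this has a Fock limit, again by Lemma \ref{lem:op} (iii). It remains to remove $P_s^N$. By (\ref{eq:dirichlet}),
\[
\|(1-P_s^N)(\ell_gV_N)\|^2\le\theta^{-1}s\,\|\nabla_N(\ell_gV_N)\|^2\le Cs .
\]
The last bound uses (R3) and the fact that $\sum_i|\partial G_N/\partial\xi_i|$ is bounded by the Lipschitz constant. This completes the induction.
\end{proof}

Take $G_N=1$ in the lemma. Every $F\in L^2(\mu)$ is the local limit of some sequence, and we obtain a linear isometry $U:L^2(\mu)\to\mF$ with $U1=\Omega$ such that
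\begin{equation}
F_N\to F\mbox{ locally}\quad\Longleftrightarrow\quad F_N\tof UF .
\label{eq:equiv}
\end{equation}
The implication to the left holds because $F_N\tof UF$ gives $\|F_N-\Phi\|\to\|F-\Phi\|_{L^2(\mu)}$ for every $\Phi\in\cC$. Let $\cR$ be the range of $U$, a closed subspace of $\mF$. The next two subsections show that $\cR=\mF$.

\subsection{Invariance of the range}

\begin{lem}\label{lem:inv}
$e^{-tH}\cR\subset\cR$ for $t\ge0$.
\end{lem}

\begin{proof}
Let $\Phi\in\cC$ and $G_N=P_t^N\Phi$. Then $G_N\tof G=e^{-tH}U\Phi$, and it suffices to show that $G\in\cR$. By Lemma \ref{lem:contr}, $G_N$ is uniformly bounded and uniformly Lipschitz.

Fix $\delta>0$. By (R1) we can choose $k$ so that replacing $\xi_i$ by $\bar\xi_i$ for $k<i\le N-k$ changes $G_N$ by less than $\delta$ in $L^2(\mu_N)$. The result is a function of the $k$ rightmost and the $k$ leftmost particles, with a uniform bound and a uniform Lipschitz constant. Let $Q$ be the reflection $(QF)(x)=F(-x)$. By tightness and the theorems of Arzel\`a--Ascoli and Stone--Weierstrass, there are finitely many $\Phi_l,\Psi_l\in\cC$ such that, along a subsequence,
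\[
\|G_N-\widetilde G_N\|\le2\delta,\qquad\widetilde G_N=\sum_l\Phi_l\cdot Q\Psi_l .
\]

We now remove the left edge. In degree $d$ the operator $Q$ is $(-1)^d$. On the polynomials in $\mF$ this is the multiplication by $\prod_i(-1)^{\lceil\omega_i/\ve\rceil}$, which converges weakly to the projection onto $\Omega$. Hence
\begin{equation}
v_N\tof v,\quad w_N\tof w\quad\Longrightarrow\quad
\la v_N,Qw_N\ra\to\la v,\Omega\ra\la\Omega,w\ra .
\label{eq:parity}
\end{equation}
Put $\widehat G=\sum_l\mu(\Psi_l)\Phi_l$. By Lemma \ref{lem:mult} the sequences $\bar\Phi_lG_N$ have Fock limits, so (\ref{eq:parity}) gives $\la G_N,\widetilde G_N\ra\to\la G,U\widehat G\ra$. It also gives
\[
\|\widetilde G_N\|^2\to\Big\|\sum_l\Phi_l\otimes\Psi_l\Big\|^2_{L^2(\mu\otimes\mu)}\ge\|\widehat G\|^2 .
\]
Expanding the squares, we find $\|G-U\widehat G\|^2\le\lim\|G_N-\widetilde G_N\|^2\le4\delta^2$. As $\delta$ is arbitrary, $G\in\cR$.
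\end{proof}

Since $H$ is self-adjoint, both $\cR$ and $\cR^\perp$ are invariant under all bounded functions of $H$. By (\ref{eq:equiv}), the operators $P_t^N$ preserve local convergence.

\subsection{Completeness}

The idea is borrowed from scattering theory. The unitary group $e^{isH}$ carries an excitation deep into the bulk, where the coupling $W$ is negligible and a local observable acts as a free field.

\begin{lem}\label{lem:onto}
$\cR=\mF$.
\end{lem}

\begin{proof}
Let $\psi\in\cR^\perp$ and $\phi\in\cR$ have finite energy, and let $z\notin\R$. We first claim that
\begin{equation}
\la T_{r_{\bar z}}\psi,T_{r_z}\phi\ra=0 .
\label{eq:orth}
\end{equation}
Write $\phi=e^{-H}\phi'$ with $\phi'\in\cR$. Since $T_{r_z}e^{-H}$ is bounded, it suffices to prove (\ref{eq:orth}) with $\phi'$ replaced by $U\Phi$, $\Phi\in\cC$. Put $\psi_N=P_1^NJe^H\psi$. By (\ref{eq:marked}) and Lemma \ref{lem:op} (iii), the left side of (\ref{eq:orth}) is then the limit of $\la\psi_N,\ell_{r_z^2}P_1^N\Phi\ra$. The second entry converges locally, so its Fock limit lies in $\cR$, while $\psi_N\tof\psi\in\cR^\perp$. This proves the claim.

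For symmetric polynomials $f,f'$ and $g=r_z^2$, formula (\ref{eq:dirichlet}) and the Leibniz rule give
\[
\theta\big\{\la H_Nf,\ell_gf'\ra-\la f,\ell_gH_Nf'\ra\big\}
=2\la\nabla_Nf,r_z^3(L_N)f'\ra-2\la r_{\bar z}^3(L_N)f,\nabla_Nf'\ra .
\]
Take $f=\psi_N$ and $f'=P_1^NJe^H\phi$. All terms converge, by (\ref{eq:riemann}), (\ref{eq:exact}) and Lemma \ref{lem:op}. The limit of the left side vanishes, by (\ref{eq:orth}) applied to the pairs $(H\psi,\phi)$ and $(\psi,H\phi)$. Therefore
\begin{equation}
\la\nabla\psi,T_{r_z^3}\phi\ra=\la T_{r_{\bar z}^3}\psi,\nabla\phi\ra .
\label{eq:comm}
\end{equation}

We apply (\ref{eq:comm}) to $\psi_s=e^{isH}\psi$ and $\phi_s=e^{isH}\phi$, with $z=\kappa^2$ and $\kappa=w-is$, where $w>0$ is fixed and $s\to\infty$. On the disc of radius $w/2$ around $w-is$ we have $|{\rm Im}\,\kappa^2|\ge cs$. Hence, by (\ref{eq:weyl}) and (\ref{eq:Wbound}), the analytic function $T_{r_{\kappa^2}}\phi_s-\phi_s\otimes e^{-\kappa\omega}$ of $\kappa$ has norm $O(1/s)$ on this disc. Since $8\kappa^2r_z^3=(\partial_\kappa^2-\kappa^{-1}\partial_\kappa)r_z$, Cauchy's estimate yields
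\[
8\kappa^2\,T_{r_z^3}\phi_s=\phi_s\otimes\omega^2e^{-\kappa\omega}+O(1/s)
=e^{isK}\big(\phi\otimes\omega^2e^{-w\omega}\big)+O(1/s).
\]
In the same way
\[
8\bar\kappa^2\,T_{r_{\bar z}^3}\psi_s=e^{isK}\big(\psi\otimes\omega^2e^{-(w+2is)\omega}\big)+O(1/s).
\]
As $\nabla e^{isH}=e^{isK}\nabla$, equation (\ref{eq:comm}) becomes
\[
\la\nabla\psi,\phi\otimes\omega^2e^{-w\omega}\ra
=\la\psi\otimes\omega^2e^{-(w+2is)\omega},\nabla\phi\ra+O(1/s).
\]
The right side tends to zero by the Riemann--Lebesgue lemma. The functions $\omega^2e^{-w\omega}$, $w>0$, span a dense subspace of $L^2(0,\infty)$. So $\la\nabla\psi,\phi\otimes f\ra=0$ for all $f\in L^2(0,\infty)$.

By (\ref{eq:nabla}) this says that $\psi$ is orthogonal to $b^*(f)\phi$ for every $f\in{\rm C}_c(0,\infty)$. Vectors $\psi$ of finite energy are dense in $\cR^\perp$. Thus $b^*(f)$ maps the vectors of finite energy in $\cR$ to vectors of finite energy in $\cR$. Starting from $\Omega\in\cR$, we conclude that $\cR$ contains all the vectors $b^*(f_1)\cdots b^*(f_n)\Omega$, and these span a dense subspace of $\mF$.
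\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

By Lemma \ref{lem:onto}, $U$ is unitary. Define $P_t=U^{-1}e^{-tH}U$. If $F_N\to F$ locally, then $P_t^NF_N\to P_tF$ locally, by (\ref{eq:equiv}). Let $\Phi_1,\dots,\Phi_n\in\cC$ and $t_1<\cdots<t_n$. The Markov property of (\ref{eq:sde}) and the convergence (\ref{eq:ale}) give
\[
\E\prod_{l=1}^n\Phi_l(A(t_l))
=\mu\big(\Phi_1P_{t_2-t_1}(\Phi_2\cdots P_{t_n-t_{n-1}}\Phi_n)\big).
\]
So $A(t)$ is Markovian with the self-adjoint semigroup $P_t$, and (i) holds.

For $F,G\in P_1\cC$, assertion (ii) is the limit of (\ref{eq:marked}), by Lemma \ref{lem:op} (iii) on the left side and local convergence on the right side. The set $UP_1\cC$ is a core of $H$, the operator $T_g$ is bounded on $\Dom(H)$, and the map $G\mapsto(g(\xi_i)G)_{i\ge1}$ from $L^2(\mu)$ to $L^2(\mu;\ell^2)$ is closed. Hence (ii) extends to the whole domain.

For uniqueness, let $g\in{\rm C}_c^\infty(\R)$ be real, and let $h\in\cG$ be $1$ on its support. By (i) and (ii), $U$ transforms $P_s\ell_gP_s$ into $(T_he^{-sH})^*T_ge^{-sH}$. This determines $U$ on products of such operators applied to $1$. As $s\downarrow0$ these vectors converge to the monomials in the $\ell_g$, because $P_s$ is strongly continuous on every $L^p(\mu)$, $p<\infty$. The monomials span a dense subspace. \qed

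\subsection{Proof of Theorem \ref{thm:exp}}

We first derive a differential equation for $UF$.

\begin{lem}\label{lem:ode}
For $F\in\cO$ and $n\ge0$, the vector $u_{F,n}=L^n\nabla UF$ is well defined, and
\begin{equation}
u_{F,n}(\omega)=\omega\,U\delta_nF+\int_0^\omega(\omega-\sigma)\,(u_{F,n+1}-Wu_{F,n})(\sigma)\,d\sigma
\label{eq:ode}
\end{equation}
on every set $\{K\le R\}$.
\end{lem}

\begin{proof}
By (R2), $L_N^n\nabla_NF$ is bounded in $\cH_N^\bullet$ for every $n$. Let $F^R$ be the part of $F\in\cH_N$ of degree at most $R/\ve$. Then $F^R\tof\1(H\le R)UF$, and $\nabla_NF^R\tof\nabla\1(H\le R)UF$ by (\ref{eq:riemann}) and (\ref{eq:exact}). Since $\nabla_NF^R$ is the part of $\nabla_NF$ of degree at most $R/\ve-1$, it follows that $UF\in\Dom(H^{1/2})$ and that $\nabla_NF\to\nabla UF$ weakly. By Lemma \ref{lem:op} (ii) and induction, $u_{F,n}$ is defined and is the weak limit of $L_N^n\nabla_NF$.

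Let $\psi$ have finite energy. For $u\in\cD$, formula (\ref{eq:weyl}) and integration by parts give
\[
\la T_{r_{\bar z}}\psi,(z-L)u\ra=\la\psi,u'(0)\ra .
\]
This extends to $u\in\Dom(L)$, because by Proposition \ref{prop:sa} both sides are continuous in the graph norm. On the other hand, with $\psi_N=P_1^NJe^H\psi$,
\[
\la r_{\bar z}(L_N)\psi_N,(z-L_N)L_N^n\nabla_NF\ra=\la\psi_N,\delta_nF\ra .
\]
Letting $N\to\infty$, we find $u_{F,n}'(0)=U\delta_nF$. Now integrate $u_{F,n}''=u_{F,n+1}-Wu_{F,n}$ twice, using $u_{F,n}(0)=0$.
\end{proof}

We expand at low energy. Consider families of kernels $v$, of the type of $\mF$ or of $\mF^\bullet$, which are square integrable on every set of bounded energy. Write $v={\sf O}(m)$ if the norm of the part of $v$ with energy at most $\eta$ is $O(\eta^m)$ as $\eta\downarrow0$. Call $v$ {\it homogeneous of order $m$} if each of its kernels in $k$ variables is a homogeneous function of degree $m-k/2$, the variable $\omega$ being counted in the case of $\mF^\bullet$. Such a $v$ is ${\sf O}(m)$. Each of the following operations changes the order of a homogeneous element, and the exponent in ${\sf O}(m)$, by the amount shown.
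\[
\begin{array}{c|c|c|c}
\psi\mapsto\omega\psi&W&v\mapsto\int_0^\omega(\omega-\sigma)v(\sigma)d\sigma&H^{-1}\nabla^*\ \ (m>1/2)\\ \hline
+3/2&+1&+2&-1/2
\end{array}
\]
For $W$ this follows from (\ref{eq:Wbound}). For $H^{-1}\nabla^*$ it follows from $\nabla^*\nabla=\theta H$ by summing over dyadic energy intervals.

We claim that, for every $m\ge0$ and all $F\in\cO$,
\begin{equation}
UF=\sum_{0\le l<m}h_l(F)+{\sf O}(m),
\label{eq:expand}
\end{equation}
with $h_l(F)$ homogeneous of order $l$. This is trivial for $m=0$. Assume it for $m$, and insert it for $U\delta_nF$ in (\ref{eq:ode}). We iterate (\ref{eq:ode}) for all $n$ simultaneously, starting from $u_{F,n}={\sf O}(0)$. Each iteration improves the exponent of the remainder by $2$, until $m+3/2$ is reached. So $u_{F,n}$ is a sum of homogeneous elements of orders $3/2,5/2,\dots,m+1/2$ and a remainder ${\sf O}(m+3/2)$. The identity
\[
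UF=\mu(F)\Omega+\theta^{-1}H^{-1}\nabla^*u_{F,0}
\]
then gives (\ref{eq:expand}) for $m+1$. The procedure computes each $h_l(F)$ from finitely many of the numbers $\mu(\delta_{n_1}\cdots\delta_{n_r}F)$.

By scaling, $\la h_l(F),e^{-tH}h_{l'}(G)\ra$ is a constant times $t^{-l-l'}$. The remainder $v$ in (\ref{eq:expand}) satisfies $\|e^{-tH/2}v\|=O(t^{-m})$. Since
\[
\E[F(A(0))G(A(t))]=\la UF,e^{-tH}UG\ra ,
\]
the expansion exists to all orders.

It remains to compute the first terms. We have $h_0(F)=\mu(F)\Omega$. The element $h_1(F)$ is the one-boson kernel $\theta^{-1/2}F_1\sqrt{\omega_1}$, the element $h_2(F)$ has exactly two bosons, and $h_l(F)$ has no vacuum component for $l\ge1$. By (\ref{eq:ode}), the terms of $u_{F,0}$ of orders $3/2$, $5/2$ and $7/2$ are
\[
\omega F_1\Omega,\qquad\omega\,h_1(\delta_0F),\qquad
\omega\,h_2(\delta_0F)+\frac{\omega^3}6F_*\Omega .
\]
The vacuum component of the term of order $9/2$ is $(1-\theta^{-1})F_1\omega^4/12$. Let $c(t)$ be the covariance in question. Components with different numbers of bosons are orthogonal, so
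\begin{align*}
-\theta c'(t)&=\la u_{F,0},e^{-tK}u_{G,0}\ra\\
&=\frac{2F_1G_1}{t^3}
+\frac{2\theta^{-1}F_2G_2+4(F_1G_*+F_*G_1)}{t^5}
+\frac{20(1-\theta^{-1})F_1G_1}{t^6}+O(t^{-7}).
\end{align*}
Integration from $t$ to $\infty$ gives (\ref{eq:cov}). The choice $F=\xi_i$, $G=\xi_j$ gives (\ref{eq:covA}). Finally, $\|P_tF-\mu(F)\|^2$ is the covariance with $G=F$ at time $2t$, which gives (\ref{eq:rate}). \qed

\end{document}
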